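\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Nonexistence of generalized quadrangles]{Nonexistence of generalized quadrangles of orders $(s,s^2-s)$ and $(s,s^2-s-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite generalized quadrangle of order $(s,t)$ with $s\geq 4$ satisfies $t=s^2$ or $t\leq s^2-2s$. The proof evaluates two sums of squares built from the cubic moments of a spherical embedding of the quadrangle. In particular, there are no generalized quadrangles of order $(4,11)$ or $(4,12)$. This completes the determination of the orders of finite generalized quadrangles with five points on a line.
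\end{abstract}

\maketitle

\section{Introduction}

This paper establishes a new restriction on the order of a finite generalized quadrangle (Theorem \ref{thm:gap}). It excludes two infinite families of orders, and it settles the existence problem for quadrangles with five points on a line (Corollary \ref{cor:four}).

Let $s$ and $t$ be positive integers. A \emph{generalized quadrangle of order $(s,t)$} is a system of points and lines with the following properties. Two distinct points lie on at most one line. Every line has $s+1$ points, and every point is on $t+1$ lines. A point outside a line $\ell$ is collinear with exactly one point of $\ell$. Our general reference is Payne--Thas \cite{PT}.

A basic problem is to decide which orders occur. The answer is known for $s\leq 3$. For $s=4$, exactly two values, $t=11$ and $t=12$, were left undecided in \cite[Chapter 6]{PT}. They belong to the families $t=s^2-s-1$ and $t=s^2-s$, which satisfy the classical necessary conditions for every $s\geq3$.

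These families contain the known orders $(2,1)$, $(2,2)$ and $(3,5)$. Dixmier and Zara excluded the order $(3,6)$ (see \cite[Chapter 6]{PT}), and Haemers \cite{Hae} excluded every strongly regular graph with the corresponding parameters. For the order $(4,12)$, Afton--Swartz \cite{AS} ruled out point-transitive and line-transitive examples. To our knowledge, no other member of either family has been decided. We decide all of them.

\begin{thm}\label{thm:nonex}
There is no generalized quadrangle of order $(s,s^2-s)$ with $s\geq 3$, and none of order $(s,s^2-s-1)$ with $s\geq 4$.
\end{thm}

In Section \ref{sec:main} we state our bound, which contains Theorem \ref{thm:nonex}, and compare it with earlier work. Section \ref{sec:proof} gives the proof.

\section{Main results}\label{sec:main}

Consider a generalized quadrangle of order $(s,t)$ with $s\geq 2$. It has $(s+1)(st+1)$ points, and
\begin{equation}\label{eq:g}
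g:=\frac{s^2(st+1)}{s+t}
\end{equation}
is an integer. Higman \cite{Hig} proved that
\[
t\leq s^2,
\]
and equality is attained whenever $s$ is a prime power. It is also classical that
\[
t\leq s^2-s \quad\text{if } t\neq s^2
\]
(see \cite[Section 1.2]{PT} for these facts). Our main theorem doubles this gap below Higman's bound.

\begin{thm}\label{thm:gap}
Suppose that a generalized quadrangle of order $(s,t)$ exists, where $s\geq 2$ and
\[
s^2-2s<t<s^2.
\]
Then $(s,t)$ is $(2,1)$, $(2,2)$ or $(3,5)$. In particular, every generalized quadrangle of order $(s,t)$ with $s\geq 4$ satisfies
\[
t=s^2\quad\text{or}\quad t\leq s^2-2s.
\]
\end{thm}

For $s=4$, Higman's bound and the integrality of $g$ leave the values $t=1,2,4,6,8,11,12,16$. Quadrangles of orders $(q,1)$, $(q,q)$, $(q,q^2)$, $(q^2,q)$, $(q^2,q^3)$ and $(q-1,q+1)$ exist for every prime power $q$ \cite[Chapters 1 and 3]{PT}. Hence we obtain the following.

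\begin{cor}\label{cor:four}
A finite generalized quadrangle of order $(4,t)$ exists if and only if $t\in\{1,2,4,6,8,16\}$.
\end{cor}

Note that the order $(4,8)$ attains the bound $t\leq s^2-2s$.

To prove Theorem \ref{thm:gap}, we view the points as a spherical two-distance set in $\R^g$. Its cubic moments define a commutative product on $\R^g$, the Norton algebra of Cameron--Goethals--Seidel \cite{CGS}. As in the three-point method of Bachoc--Vallentin \cite{BV}, we first fix one point, and we determine the spectrum of multiplication by that point. This lets us evaluate certain sums of squares of commutators. They vanish for the two families above. The resulting commuting operators give integrality conditions, which hold only for the three exceptional orders.

Two further connections should be mentioned. Commutators of multiplication operators were studied as an analogue of curvature by Fox \cite{Fox}, and our identity \eqref{eq:comm} is the condition that he calls projective associativity. Fickus--Jasper--Mixon \cite{FJM} used a rank argument at a fixed point to obtain a gap below Gerzon's bound for complex equiangular tight frames, and Lemma \ref{lem:sub} is in a similar spirit. For other recent applications of multipoint positivity to strongly regular graphs, see Liao--Yu \cite{LY}. No computer calculation is used below.

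\section{Proof of the gap theorem}\label{sec:proof}

Fix a generalized quadrangle of order $(s,t)$ with $s\geq2$ and $t<s^2$, and let $X$ be its point set. We write $x\sim y$ if $x$ and $y$ are distinct and collinear. The symbol $\E$ denotes the average over $X$, and several point variables are always averaged independently.

Let $V$ be the space of real functions on $X$ whose sum on every line is zero. Every $f\in V$ has $\E f=0$. We give $V$ the inner product
\[
\ip{f}{h}:=g\,\E[fh].
\]
We write $fh^*$ for the operator $k\mapsto\ip{h}{k}f$, and we use the Hilbert--Schmidt norm for operators and tensors. For $x\in X$, define
\[
\ph_x(y):=\begin{cases}1&\text{if }y=x,\\ -1/s&\text{if }y\sim x,\\ 1/s^2&\text{otherwise.}\end{cases}
\]
The following is the standard spherical embedding. We include the short proof.

\begin{fact}\label{fact:emb}
Each $\ph_x$ is a unit vector in $V$, and $\ip{\ph_x}{f}=f(x)$ for all $f\in V$. Moreover $\dim V=g$, and every orthonormal basis $e_1,\dots,e_g$ of $V$ satisfies
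\begin{equation}\label{eq:frame}
\sum_i e_i\otimes e_i=g\,\E_x[\ph_x\otimes\ph_x].
\end{equation}
\end{fact}

\begin{proof}
The sum of $\ph_x$ is $1-s/s=0$ on a line through $x$, and $-1/s+s/s^2=0$ on any other line. A function $f\in V$ has sum $-(t+1)f(x)$ on $\{y\mid y\sim x\}$, and hence sum $tf(x)$ on the points not collinear with $x$. Therefore
\[
\sum_{y}\ph_x(y)f(y)=\Bigl(1+\frac{t+1}{s}+\frac{t}{s^2}\Bigr)f(x)=\frac{|X|}{g}f(x).
\]
This gives $\ip{\ph_x}{f}=f(x)$, and so $\|\ph_x\|=1$ and $g\,\E_x[\ph_x\ph_x^*]=I$. The last identity is \eqref{eq:frame}, and its trace gives $\dim V=g$.
\end{proof}

In particular, the vectors $\ph_x$ span $V$, their sum over any line is zero, and $\E_x\ph_x=0$.

Theorem \ref{thm:gap} reduces to the following proposition.

\begin{prop}\label{prop:main}
\begin{enumerate}
\item If $t=s^2-s$, then $s$ divides $2$.
\item If $t=s^2-s-1$ and $s\geq3$, then $s+1$ divides $4$.
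\end{enumerate}
\end{prop}

Indeed, suppose that $s^2-2s<t<s^2$, and write $s+t=s^2-j$, so that $|j|<s$. Modulo $s+t$ we have $t\equiv-s$ and $s^2\equiv j$. By \eqref{eq:g}, the number $s^2-j$ divides $j(j-1)$. Since $0\leq j(j-1)<s^2-j$, we get $j\in\{0,1\}$, and Proposition \ref{prop:main} leaves only the three stated orders. The last assertion of Theorem \ref{thm:gap} then follows from Higman's bound.

\subsection{The Norton algebra}

Put
\[
\beta:=\frac{s+t}{s^2-t},\qquad N:=s^2\beta,\qquad \kappa:=(s-1)N.
\]
Define a symmetric trilinear form $T$ and a commutative product $\star$ on $V$ by
\[
T(f,h,k)=\ip{f\star h}{k}:=Ng\,\E[fhk].
\]
Let $L_f$ be the symmetric operator $h\mapsto f\star h$. For a point $x$ we abbreviate $L_{\ph_x}$ to $L_x$. We fix an orthonormal basis $(e_i)$ of $V$ and write $L_i:=L_{e_i}$ and $T_{ijk}:=T(e_i,e_j,e_k)$. By Fact \ref{fact:emb},
\begin{equation}\label{eq:T}
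T=Ng\,\E_x[\ph_x^{\otimes3}],\qquad L_f=Ng\,\E_x[f(x)\,\ph_x\ph_x^*].
\end{equation}
Finally, put
\[
U_x:=\{f\in V\mid f(x)=0\text{ and }f(y)=0\text{ for all }y\sim x\}.
\]

\begin{lem}\label{lem:spec}
The operator $L_x$ acts as $s-1$ on $\R\ph_x$, as $\beta$ on $U_x$, and as $-1$ on the orthogonal complement of $\R\ph_x\oplus U_x$. Moreover,
\begin{equation}\label{eq:traces}
\tr L_f=0,\quad \tr(L_fL_h)=\kappa\ip{f}{h},\quad \sum_ie_i\star e_i=0,\quad \sum_iL_i^2=\kappa I.
\end{equation}
\end{lem}

\begin{proof}
If $f\in U_x$, then $\ph_xf=f/s^2$ pointwise, so $L_xf=\beta f$.

Let $\ell$ be a line, and let $V_\ell$ be the span of the $\ph_y$ with $y\in\ell$. For $z\notin\ell$, let $\pi(z)$ be the point of $\ell$ collinear with $z$. Every $f\in V_\ell$ satisfies $f(z)=-f(\pi(z))/s$, because the generators do. Every $k\in V$ has sum $-tk(y)$ on $\pi^{-1}(y)$. Thus, for $f,h,p\in V_\ell$ and $k\in V$,
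\[
\sum_Xfhk=\Bigl(1-\frac{t}{s^2}\Bigr)\sum_\ell fhk,\qquad
\sum_Xpk=\Bigl(1+\frac ts\Bigr)\sum_\ell pk.
\]
Since $N(1-t/s^2)=s(1+t/s)$ and $\sum_\ell k=0$, it follows that $f\star h=sp$ whenever $fh-p$ is constant on $\ell$.

Now let $x,y$ be distinct points of $\ell$, and put $h=\ph_y+\ph_x/s$, so that $h(x)=0$. On $\ell$ we have $\ph_x^2=(1-1/s)\ph_x+1/s$ and $\ph_xh=-h/s$. Hence $L_x\ph_x=(s-1)\ph_x$ and $L_xh=-h$. As $y$ ranges over all points with $y\sim x$, these functions $h$ are orthogonal to $\ph_x$ and span $U_x^\perp$ together with $\ph_x$. This proves the first assertion.

By \eqref{eq:T}, we have $\tr L_f=Ng\,\E f=0$ and
\[
\tr(L_fL_h)=Ng\,\E_x[f(x)\ip{\ph_x\star\ph_x}{h}]=\kappa\ip{f}{h}.
\]
The other two identities follow from $\sum_i\ip{e_i\star e_i}{f}=\tr L_f$ and $\sum_i\ip{L_if}{L_ih}=\tr(L_fL_h)$.
\end{proof}

\subsection{The case $t=s^2-s$}

\begin{proof}[Proof of Proposition $\ref{prop:main}\,(1)$]
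Here
\[
\beta=s,\qquad g=s^3-s^2+1,\qquad \kappa=s^3(s-1)=s(g-1).
\]
Lemma \ref{lem:spec} gives
\begin{equation}\label{eq:quad}
L_x^2=(s-1)L_x+sI-s\,\ph_x\ph_x^*,
\end{equation}
and hence $\tr L_x^3=(s-1)(\kappa-s)$.

We claim that, for all $f,h\in V$,
\begin{equation}\label{eq:comm}
[L_f,L_h]+s(fh^*-hf^*)=0.
\end{equation}
By the symmetry of $T$ and by \eqref{eq:T},
\begin{align*}
\sum_{i,j}\tr(L_iL_jL_iL_j)
&=\sum_{i,j,a,b,c,d}T_{iab}T_{jbc}T_{icd}T_{jda}
=\sum_{i,a,b}T_{iab}\tr(L_iL_aL_b)\\
&=Ng\,\E_x[\tr L_x^3]=\kappa g(\kappa-s).
\end{align*}
Put $C_{ij}=[L_i,L_j]$ and $D_{ij}=e_ie_j^*-e_je_i^*$. Using \eqref{eq:traces}, we obtain
\begin{align*}
\sum_{i,j}\|C_{ij}\|^2&=2\sum_{i,j}\bigl(\tr(L_i^2L_j^2)-\tr(L_iL_jL_iL_j)\bigr)=2s\kappa g,\\
\sum_{i,j}\ip{C_{ij}}{D_{ij}}&=2\sum_{i,j}\bigl(\ip{e_i\star e_i}{e_j\star e_j}-\|e_i\star e_j\|^2\bigr)=-2\kappa g,\\
\sum_{i,j}\|D_{ij}\|^2&=2g(g-1).
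\end{align*}
Therefore
\[
\sum_{i,j}\|C_{ij}+sD_{ij}\|^2=2sg\bigl(s(g-1)-\kappa\bigr)=0,
\]
which proves \eqref{eq:comm}.

Define symmetric operators on $\R\oplus V$ by
\[
M_f:=\begin{pmatrix}0&\sqrt s\,f^*\\ \sqrt s\,f&L_f\end{pmatrix}.
\]
Then
\[
M_fM_h=\begin{pmatrix}s\ip fh&\sqrt s\,(f\star h)^*\\ \sqrt s\,f\star h&L_fL_h+s\,fh^*\end{pmatrix}.
\]
By \eqref{eq:comm}, these operators commute. Also $\tr M_f=0$ and
\[
\tr(M_fM_h)=(\kappa+2s)\ip fh=s(g+1)\ip fh.
\]
By \eqref{eq:quad}, we have $M_{\ph_x}^2=(s-1)M_{\ph_x}+sI$. Thus the operators
\[
Q_x:=\frac{I+M_{\ph_x}}{s+1}\qquad(x\in X)
\]
are commuting orthogonal projections. Each $Q_xQ_y$ is therefore a projection, and its trace is an integer. For noncollinear points $x$ and $y$,
\[
\tr(Q_xQ_y)=\frac{(g+1)(1+1/s)}{(s+1)^2}=\frac{s^3-s^2+2}{s(s+1)}=s-2+\frac2s .
\]
Hence $s$ divides $2$.
\end{proof}

\subsection{The case $t=s^2-s-1$}

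From now on, $t=s^2-s-1$ and $s\geq3$. Then
\[
|X|=(s+1)^2(s-1)^2,\qquad \beta=s-1,\qquad N=g=s^2(s-1).
\]
Let $P_x$ be the orthogonal projection onto $W_x:=\R\ph_x\oplus U_x$. By Lemma \ref{lem:spec},
\begin{equation}\label{eq:two}
L_x=sP_x-I,\qquad L_x^2=(s-2)L_x+(s-1)I.
\end{equation}
Since $\tr L_x=0$, the dimension of $W_x$ is $m:=g/s=s(s-1)$. The next two lemmas show that $W_x$ is an associative subalgebra.

\begin{lem}\label{lem:sub}
For every point $x$, we have $W_x\star W_x\subset W_x$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:iso}
P_xP_yP_x=s^{-2}P_x\qquad\text{for }y\sim x.
\end{equation}
Let $\ell$ be the line through $x$ and $y$. Let $S\colon\bigoplus_{z\in\ell}W_z\to V$ be the summation map on the external orthogonal direct sum. Since $\sum_{z\in\ell}L_z=0$,
\[
SS^*=\sum_{z\in\ell}P_z=\frac{s+1}{s}I.
\]
Hence $I-\frac{s}{s+1}S^*S$ is an orthogonal projection of rank $(s+1)m-g=m$. We can therefore write
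\[
(s+1)I-s\,S^*S=B^*B,\qquad B=(B_z)_{z\in\ell},\quad B_z\colon W_z\to\R^m.
\]
The diagonal blocks give $B_z^*B_z=I$. As $\dim W_z=m$, each $B_z$ is an isometry onto $\R^m$. The $(y,x)$ block gives $-sP_y|_{W_x}=B_y^*B_x$, which is again an isometry. This proves \eqref{eq:iso}.

Now let $f,h\in W_x$. For every point $y$ we have $(f\star h)(y)=\ip{L_yf}{h}$. By \eqref{eq:two} and \eqref{eq:iso}, this equals $(s-1)\ip fh$ for $y=x$, and $(1/s-1)\ip fh$ for $y\sim x$. Thus $f\star h-(s-1)\ip fh\ph_x$ lies in $U_x$.
\end{proof}

\begin{lem}\label{lem:assoc}
For every point $x$ and all $f,h\in V$, we have $P_x[L_f,L_h]P_x=0$.
\end{lem}

\begin{proof}
We first establish the identities
\begin{equation}\label{eq:avg}
\E_yL_y=0,\qquad \E_yL_y^2=(s-1)I,\qquad \E_y[L_yL_fL_y]=(s-2)L_f.
\end{equation}
The first two follow from $\E_y\ph_y=0$ and \eqref{eq:two}. For the third, let $u,w\in V$. By \eqref{eq:frame}, \eqref{eq:T} and \eqref{eq:two},
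\begin{align*}
\E_y\ip{L_fL_yu}{L_yw}
&=\frac1g\sum_i\ip{L_fL_ue_i}{L_we_i}=\frac1g\tr(L_fL_uL_w)\\
&=g\,\E_y\bigl[f(y)\ip{L_y^2u}{w}\bigr]=(s-2)\ip{L_fu}{w}.
\end{align*}
In the last step we used $\E f=0$ and $g\,\E_y[f(y)\ph_y]=f$.

Next we evaluate
\[
\Xi:=\E_{x,y,z}\tr(L_xL_yL_zL_xL_yL_z).
\]
For a fixed point $x$ and $0\leq r\leq3$, put
\[
A_r:=\ip{T}{(L_x^{\otimes r}\otimes I^{\otimes(3-r)})T}.
\]
Since $T$ is symmetric, the positions of the factors $L_x$ do not matter. By \eqref{eq:frame}, \eqref{eq:traces} and \eqref{eq:avg},
\begin{gather*}
A_0=\sum_i\tr L_i^2=\kappa g,\qquad A_1=\sum_i\tr(L_xL_i^2)=0,\\
A_2=\sum_i\tr(L_xL_iL_xL_i)=(s-2)\kappa g.
\end{gather*}
Lemma \ref{lem:sub} says that $P_x\otimes P_x\otimes(I-P_x)$ annihilates $T$. Hence
\begin{align*}
0&=\ip{T}{\bigl((L_x+I)\otimes(L_x+I)\otimes((s-1)I-L_x)\bigr)T}\\
&=(s-1)A_0+(2s-3)A_1+(s-3)A_2-A_3,
\end{align*}
so $A_3=(s^2-4s+5)\kappa g$ for every $x$. On the other hand, \eqref{eq:frame} gives
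\[
g^3\,\Xi=\sum T_{iab}T_{jbc}T_{kcd}T_{idp}T_{jpq}T_{kqa},
\]
with summation over all nine indices. Substituting \eqref{eq:T} for the first factor, we find
\[
g^3\,\Xi=g^2\,\E_x\sum (L_x)_{jc}(L_x)_{dp}(L_x)_{kq}\,T_{kcd}\,T_{jpq}=g^2A_3.
\]
Thus
\begin{equation}\label{eq:Xi}
\Xi=\bigl((s-2)^2+1\bigr)\kappa.
\end{equation}

Now put $C_{yz}=[L_y,L_z]$, a skew-symmetric operator. Since $sP_x=I+L_x$ and $\E_xL_x=0$,
\[
s^2\,\E_x\|P_xC_{yz}P_x\|^2=-\tr C_{yz}^2-\E_x\tr(L_xC_{yz}L_xC_{yz}).
\]
We average the two terms over $y$ and $z$. By \eqref{eq:avg} and \eqref{eq:Xi},
\begin{align*}
-\E\tr C_{yz}^2&=2\,\E\tr(L_y^2L_z^2)-2\,\E\tr(L_yL_zL_yL_z)\\
&=2(s-1)\kappa-2(s-2)\kappa=2\kappa,\\
\E\tr(L_xC_{yz}L_xC_{yz})&=2\,\Xi-2\,\E\tr(L_xL_yL_zL_xL_zL_y)\\
&=2\,\Xi-2(s-2)^2\kappa=2\kappa.
\end{align*}
Therefore $\E_{x,y,z}\|P_xC_{yz}P_x\|^2=0$, and every term in this average vanishes. The lemma follows because the vectors $\ph_y$ span $V$.
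\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop:main}\,(2)$]
Fix a point $x$. By Lemmas \ref{lem:sub} and \ref{lem:assoc}, the operators $L_f$ with $f\in W_x$ restrict to commuting symmetric operators on $W_x$. Let $b_1,\dots,b_m$ be an orthonormal basis of common eigenvectors. The product $b_i\star b_j$ is a multiple of both $b_i$ and $b_j$, so
\[
b_i\star b_j=0\quad(i\neq j),\qquad b_i\star b_i=\alpha_ib_i
\]
for some real numbers $\alpha_i$. By \eqref{eq:two}, every point $z$ satisfies
\[
\alpha_ib_i(z)=\ip{L_zb_i}{b_i}\leq s-1,
\]
with equality for $z=x$. In particular $b_i(x)\neq0$, and the function $\psi_i:=b_i/b_i(x)=\alpha_ib_i/(s-1)$ satisfies $\psi_i\leq1$ on $X$.

Put $w_i:=1/(g\,b_i(x)^2)>0$. Then
\[
\E\psi_i=0,\qquad \E\psi_i^2=w_i,\qquad \E\psi_i^3=\frac{\alpha_i}{g^2\,b_i(x)^3}=(s-1)w_i^2.
\]
Consequently,
\begin{equation}\label{eq:cubic}
0\leq\E\bigl[(1-\psi_i)(\psi_i+w_i)^2\bigr]=w_i(1-sw_i).
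\end{equation}
Thus $w_i\leq1/s$, that is, $b_i(x)^2\geq s/g=1/m$. Since $\ph_x$ is a unit vector in $W_x$, we also have $\sum_ib_i(x)^2=1$. Hence $w_i=1/s$ for every $i$. Equality then holds in \eqref{eq:cubic}, so $\psi_i$ takes only the values $1$ and $-1/s$.

It follows that $(1+s\psi_i)/(s+1)$ is the indicator function of a set $O_i\subset X$. Note that $m\geq3$. The functions $\psi_1,\psi_2,\psi_3$ have mean zero and are pairwise orthogonal, and $\E[\psi_1\psi_2\psi_3]=0$ because $b_1\star b_2=0$. Therefore
\[
|O_1\cap O_2\cap O_3|=\frac{|X|}{(s+1)^3}=\frac{(s-1)^2}{s+1}=s-3+\frac4{s+1}.
\]
Hence $s+1$ divides $4$.
\end{proof}

\begin{rem}
The proof uses the lines of the quadrangle, in Lemmas \ref{lem:spec} and \ref{lem:sub}, and not only the parameters of its collinearity graph. We make no claim about arbitrary strongly regular graphs with parameters $(225,48,3,12)$ or $(245,52,3,13)$, which are those corresponding to the orders $(4,11)$ and $(4,12)$.
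\end{rem}

\end{document}
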